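\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\sK}{{\mathcal K}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\fa}{{\mathfrak a}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}

\title[Euler symmetries and nef tangent bundles]{Euler symmetries and Fano manifolds with nef tangent bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
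We prove the Campana--Peternell conjecture, in every dimension, for Fano manifolds of Picard number one and pseudoindex at most four. We also prove it for pseudoindex five when the minimal rational curves through a point form a threefold with $b_2=1$. The proof combines Euler symmetries of isotrivial families of rational curves with a cohomological obstruction to non-isotrivial ones.
\end{abstract}

\maketitle

\section{Introduction}

Varieties are defined over $\C$, and cohomology has rational coefficients.

The {\em pseudoindex} of a Fano manifold $X$ is the least anticanonical degree of a rational curve on $X$. Mori's characterization of projective space by the ampleness of its tangent bundle led Campana and Peternell \cite{CP} to the following conjecture.

\begin{conjecture}\label{c.CP}
A Fano manifold with nef tangent bundle is rational homogeneous.
\end{conjecture}

It is known in dimension at most five (\cite{CP}, \cite{CP2}, \cite{Mk}, \cite{H06}, \cite{Wa}, \cite{Ka}), and the recent preprint \cite{OAI} proves it in dimension six. For $b_2(X)=1$ and arbitrary dimension, Mok \cite{Mk} and Hwang \cite{H06} settled the case of pseudoindex three. As far as we know, the next case has been open beyond dimension six. To describe the approach through rational curves, we fix some terminology.

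\begin{definition}\label{d.family}
Let $X$ be a Fano manifold with $b_2(X)=1$.
\begin{itemize}
\item[(1)] A {\em smooth family} on $X$ is an irreducible component $\sK$ of the normalized space of rational curves on $X$ such that $\sK$ is proper and all its members are free.
\item[(2)] We write $\pi:\sU\to\sK$ for the universal family and $e:\sU\to X$ for the evaluation map. A fiber of $\pi$ is denoted by $\ell$, and we put $\sK_x=e^{-1}(x)$ and $p=\dim\sK_x$.
\item[(3)] The family is {\em isotrivial} if the varieties $\sK_x$, $x\in X$, are all isomorphic.
\end{itemize}
\end{definition}

By Sections II.2 and II.3 of \cite{Ko}, $\sK$ is a projective manifold, $\pi$ is a smooth $\BP^1$-fibration, $e$ is smooth, and the members of $\sK$ have anticanonical degree $p+2$. The fibers of $e$ are connected because $X$ is simply connected. If $T_X$ is nef, any component consisting of curves of least degree is a smooth family. We will use two characterizations of homogeneous spaces, which are the main theorems of \cite{OSW} and \cite{OSWW}, respectively.

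\begin{theorem}\label{t.known}
\begin{itemize}
\item[(a)] In Definition \ref{d.family}, if $\sK_x$ is rational homogeneous for every $x\in X$, then so is $X$.
\item[(b)] A Fano manifold all of whose elementary contractions are smooth $\BP^1$-fibrations is a complete flag manifold $G/B$.
\end{itemize}
\end{theorem}

The difficulty in applying (a) is that $\sK_x$ may be inhomogeneous and may vary with $x$. Both phenomena occur on manifolds that narrowly fail to carry a smooth family. For example, on a general linear section of ${\rm Gr}(2,6)$ of codimension two, the lines through a general point form $\BP^1\times\BP^1$, and this surface jumps to the second Hirzebruch surface along a divisor. Our main result is the following.

\begin{theorem}\label{t.main}
Let $X$ be a Fano manifold with $b_2(X)=1$ carrying a smooth family. Assume that $p\le2$, or that $p=3$ and $b_2(\sK_x)=1$. Then $X$ is rational homogeneous.
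\end{theorem}

\begin{corollary}\label{c.main}
Conjecture \ref{c.CP} holds in all dimensions for Fano manifolds of Picard number one and pseudoindex at most four. Those of pseudoindex four are $\BP^3$, the quadric $Q^4$, the Lagrangian Grassmannian ${\rm LG}(3,6)$ and the orthogonal Grassmannian ${\rm OG}(2,7)$.
\end{corollary}

We do not prove Conjecture \ref{c.CP} in general. In particular, the case $p=3$ with $b_2(\sK_x)>1$ is left open.

Our starting point is an idea from Hwang's study \cite{H22} of isotrivial Legendrian cone structures. There, either the associated $G$-structure has a horizontal splitting, or the fiber is Euler-symmetric in the sense of \cite{FH} and therefore homogeneous. In \cite{H22} the Euler symmetries come from contact prolongations. For an isotrivial smooth family with reductive structure group, we obtain them from the splitting of the $G$-structure along the rational curves, and we obtain them at every point. This gives Theorem \ref{t.Euler}, valid for all $p$.

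Theorem \ref{t.main} then follows from Theorems \ref{t.2} and \ref{t.3}, which control the variation of $\sK_x$. Their main tool is Proposition \ref{p.finite}, which extracts a positive semidefinite Hermitian form from the two fibrations of $\sU$. It does the work of the finite type condition for Cartan matrices when no Weyl group is available. The use of reflections and Bott--Samelson towers is borrowed from \cite{OSWW}. Chern class arguments for $p=1$ go back to \cite{Mk} and \cite{H06}, and the division into cases by a relative Mori contraction follows Kanemitsu's treatment of dimension five \cite{Ka}.

\section{Euler symmetries and isotrivial families}\label{s.Euler}

From now on we are in the setting of Definition \ref{d.family}, with $p>0$. Write $T^\pi$ and $T^e$ for the relative tangent bundles of $\pi$ and $e$, and put $\alpha=c_1(T^\pi)$. The goal of this section is the following.

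\begin{theorem}\label{t.Euler}
Suppose that $\sK$ is isotrivial with fiber $F$ and that $\Aut^0(F)$ is a reductive linear group. Then $F$ and $X$ are rational homogeneous.
\end{theorem}

\begin{definition}\label{d.Euler}
\begin{itemize}
\item[(1)] A point $z$ of a projective manifold $F$ is an {\em Euler point} if some $\C^\times$-action on $F$ fixes $z$ and acts on $T_{F,z}$ with all weights equal to $1$.
\item[(2)] For a fiber $\ell\cong\BP^1$ of $\pi$, let $Y_\ell=\ell\times_X\sU\to\ell$ be the family of the varieties $\sK_x$ along $\ell$. Its {\em tautological section} $\sigma\subset Y_\ell$ is the diagonal. The normal bundle of $\sigma$ is $T^e|_\ell$.
\end{itemize}
\end{definition}

The next lemma is standard.

\begin{lemma}\label{l.basic}
\begin{itemize}
\item[(i)] $T^e|_\ell\cong\sO(-1)^{\oplus p}$ for every fiber $\ell$ of $\pi$.
\item[(ii)] $\alpha\cdot C<0$ for every curve $C$ contained in a fiber of $e$.
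\end{itemize}
\end{lemma}

\begin{proof}
Let $f=e|_\ell$. Locally over $\sK$, the space $\sU$ is the quotient of ${\rm Hom}(\BP^1,X)\times\BP^1$ by $\Aut(\BP^1)$. Hence $T^e|_\ell$ is the quotient of the kernel of $H^0(f^*T_X)\otimes\sO\to f^*T_X$ by the kernel of $H^0(T_\ell)\otimes\sO\to T_\ell$. As $f$ is free, these kernels are $\sO(-1)^{\oplus p+2}$ and $\sO(-1)^{\oplus2}$. This gives (i).

For (ii), pull $\pi$ back to the normalization of $C$. The resulting ruled surface maps generically finitely to $X$, and the section defined by $C$ is contracted. So this section has negative self-intersection, and that number is $\alpha\cdot C$.
\end{proof}

\begin{proposition}\label{p.Euler}
Suppose that all fibers of $Y_\ell\to\ell$ are isomorphic to $F$, and put $G=\Aut^0(F)$.
\begin{itemize}
\item[(i)] If $G$ is a reductive linear group, then $\sigma$ meets each fiber in an Euler point.
\item[(ii)] In any case, $F$ is uniruled.
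\end{itemize}
\end{proposition}

\begin{proof}
By \cite{FG} and the simple connectedness of $\ell$, the family $Y_\ell$ is associated with a holomorphic principal $G$-bundle.

In case (i), Grothendieck's theorem \cite{Gr} says that this bundle is induced from $\sO(1)$ by a homomorphism $\lambda:\C^\times\to G$. Thus $\lambda$ acts on $Y_\ell$ over $\ell$, with fixed locus $F^\lambda\times\ell$. By Lemma \ref{l.basic} (i), the section $\sigma$ does not deform, so it is fixed. It is therefore the graph of a map $g$ from $\ell$ to a component $F_0$ of $F^\lambda$. The bundle $g^*T_{F_0}$ is a direct summand of $\sO(-1)^{\oplus p}$, so it has no nonzero section. This forces $g$ to be constant and $F_0$ to be a point. Up to a common sign, the weights of $\lambda$ at this point are the degrees of the summands of the normal bundle of $\sigma$. Hence $F_0$ is an Euler point.

If $F$ is not uniruled, then $G$ is an abelian variety. As $G$ is commutative, its vector fields on $F$ extend to vertical vector fields on $Y_\ell$. A nonzero one has no zeros, and so gives a nonzero section of $T^e|_\ell$. It follows that $G$ is trivial. Then (i) applies and is absurd.
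\end{proof}

\begin{proof}[Proof of Theorem \ref{t.Euler}]
Every point of $\sU$ lies on a fiber of $\pi$. So every $z\in F$ is an Euler point, for some $\lambda:\C^\times\to G=\Aut^0(F)$. The map ${\rm Lie}(G)\to T_{F,z}$ is $\lambda$-equivariant, so it kills the parabolic subalgebra on which $\lambda$ has nonpositive weights. Thus the orbit $G\cdot z$ is closed.

Conjugating $\lambda$ into a fixed maximal torus of $G$, we see also that every orbit contains an isolated fixed point of that torus. So $F$ is a finite union of closed orbits, and hence a single one. Now apply Theorem \ref{t.known} (a).
\end{proof}

\section{The reflection and finite orbits}\label{s.finite}

Put $R=H^*(\sU)$, and regard $R_X=H^*(X)$ and $R_\sK=H^*(\sK)$ as subrings of $R$. Since $X$ is simply connected, Deligne's theorem \cite{De} shows that $R\to H^*(\sK_x)$ is surjective and that any homogeneous lift of a basis of $H^*(\sK_x)$ is a basis of $R$ over $R_X$. On the other side, $R=R_\sK\oplus\alpha R_\sK$ and $\alpha^2\in R_\sK$.

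\begin{definition}\label{d.s}
\begin{itemize}
\item[(1)] Let $\xi\in H^2(X)$ be the class with $\xi\cdot\ell=1$.
\item[(2)] The {\em reflection} $s$ is the ring automorphism of $R$ which fixes $R_\sK$ and sends $\alpha$ to $-\alpha$. Define $\partial:R\to R_\sK$ by $u-s(u)=\alpha\,\partial u$. Its kernel is $R_\sK$.
\end{itemize}
\end{definition}

For $D,D'\in H^2(\sU)$ we have $s(D)=D-(D\cdot\ell)\alpha$, and therefore
\begin{equation}\label{e.partial}
\partial(DD')=(D\cdot\ell)D'+(D'\cdot\ell)D-(D\cdot\ell)(D'\cdot\ell)\alpha .
\end{equation}

\begin{lemma}\label{l.meet}
$R_X\cap R_\sK=\Q$. Thus $\partial$ is injective on $H^i(X)$ for $i>0$.
\end{lemma}

\begin{proof}
Let $Z_0$ be a general point of $\sU$. Define $Z_{k+1}$ to be $Z_k\times_X\sU$ or $Z_k\times_\sK\sU$ alternately, and map it to $\sU$ by the second projection. Each $Z_k$ is a projective manifold. By induction on $k$, a class of positive degree in $R_X\cap R_\sK$ pulls back to zero on $Z_k$.

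As $b_2(X)=1$, two general points of $X$ are joined by a chain of members of $\sK$ (Section IV.4 of \cite{Ko}). So $Z_k\to\sU$ is surjective for large $k$, and pull-back by it is injective.
\end{proof}

\begin{definition}\label{d.model}
A {\em model} consists of the following data.
\begin{itemize}
\item[(1)] A finitely generated graded $\C$-algebra $P$, of positive Krull dimension, with $P^0=\C$.
\item[(2)] Graded subalgebras $P_X$ and $P_\sK$, together with a finite homogeneous basis of $P$ over each of them, containing $1$.
\item[(3)] A homomorphism $P\to R\otimes\C$ sending $P^i$ to $H^{2i}$, $P_X$ to $R_X\otimes\C$ and $P_\sK$ to $R_\sK\otimes\C$. The images of the two bases are required to be linearly independent over $R_X\otimes\C$ and $R_\sK\otimes\C$, respectively.
\end{itemize}
The kernel of the homomorphism in (3) is denoted by $I$.
\end{definition}

\begin{proposition}\label{p.finite}
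For any model, the following hold.
\begin{itemize}
\item[(i)] A nonzero homogeneous element of $I$ of least degree lies in $P_X\cap P_\sK$.
\item[(ii)] There are a nonempty finite set $S\subset\Spec P$ and weights $m_z>0$ for $z\in S$ with the following properties. The set $S$ misses the vertex and is a union of fibers of $\Spec P\to\Spec P_X$. The Hermitian form
$$\langle u,v\rangle=\sum_{z\in S}m_z\,u(z)\overline{v(z)}$$
satisfies $\langle u,v\rangle=0$ whenever $v\in P'$ and ${\rm tr}_{P/P'}(u)=0$. Here $P'$ may be $P_\sK$, or any subalgebra containing $P_X$ over which $P$ is free.
\end{itemize}
\end{proposition}

\begin{proof}
Call an ideal of $P$ {\em balanced} if it can be generated by elements of $P_X$ and also by elements of $P_\sK$. Let $\fa\subsetneq I$ be a homogeneous balanced ideal, and let $r\in I\setminus\fa$ be homogeneous of least degree. Expand $r$ in the basis of $P$ over $P_X$. By Definition \ref{d.model} (3), all the coefficients lie in $I$. Apart from the coefficient of $1$, they have smaller degree than $r$, so they lie in $\fa$. Thus $r$ is congruent modulo $\fa$ to an element of $P_X$, and likewise to an element of $P_\sK$.

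Taking $\fa=0$ gives (i). In general, we see that $\fa+(r)$ and $\fa+(r-1)$ are balanced.

Starting from $\fa=0$ and replacing $\fa$ by $\fa+(r)$, we reach $I$ in finitely many steps. Each step lowers the Krull dimension of the quotient by at most one, and $P/I$ is finite-dimensional. So at some step $\dim P/\fa=1$ and $\dim P/(\fa+(r))=0$. Then
$$A=P/(\fa+(r-1))$$
is a nonzero finite-dimensional algebra. Let $S$ be the set of its points, and let $m_z$ be the length of $A$ at $z$.

Since $\fa+(r-1)$ is balanced, $A=P\otimes_{P'}A'$ for a quotient $A'$ of $P'$. For a point $y$ of $\Spec A'$ of length $m_y$, computing the trace of $u$ on the summand of $A$ over $y$ gives
$$\sum_{z\mapsto y}m_z\,u(z)=m_y\,({\rm tr}_{P/P'}u)(y).$$
This proves (ii).
\end{proof}

We write $|u|^2=\langle u,u\rangle$.

\section{The reflection and families of surfaces}\label{s.2}

The main result of this section is the following.

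\begin{theorem}\label{t.2}
If $p\le2$, then $X$ is rational homogeneous.
\end{theorem}

The essential case is that of the Hirzebruch surfaces $\Sigma_k$, $k\ge0$.

\begin{proposition}\label{p.ruled}
Suppose that $e$ is a composite $\sU\stackrel{\varphi}{\to}\sU'\to X$ of two smooth $\BP^1$-fibrations. Then $\sK_x\cong\BP^1\times\BP^1$ for all $x\in X$.
\end{proposition}

Lemmas \ref{l.degree}--\ref{l.pos} are in the setting of this proposition. Let $\beta$ and $\gamma$ be the first Chern classes of the relative tangent bundles of $\varphi$ and of $\sU'\to X$. Then $\xi,\beta,\gamma$ is a basis of $H^2(\sU)$, and $1,\beta,\gamma,\beta\gamma$ is a basis of $R$ over $R_X$. Moreover,
$$\gamma^2\in H^4(X),\qquad\beta^2\in H^4(\sU')=H^4(X)\oplus\Q\,\xi\gamma .$$
If $\sK_x\cong\Sigma_k$, let $\Gamma\subset\sK_x$ be a fiber of $\varphi$ and let $C\subset\sK_x$ be a section with $C^2=-k$. Then
\begin{equation}\label{e.numbers}
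\beta\cdot\Gamma=2,\qquad\gamma\cdot\Gamma=0,\qquad\beta\cdot C=-k,\qquad\gamma\cdot C=2 .
\end{equation}

\begin{lemma}\label{l.degree}
We have $\beta\cdot\ell=\gamma\cdot\ell=-1$, and $\xi^2,\gamma^2$ is a basis of $H^4(X)$.
\end{lemma}

\begin{proof}
By Lemma \ref{l.basic} (i), $(\beta+\gamma)\cdot\ell=-2$ and ${\rm End}(T^e)$ is pulled back from $\sK$. Its second Chern class is $-D^2$, where $D=\beta-\gamma$. So $\partial(D^2)=0$, and by \eqref{e.partial} either $D\cdot\ell=0$ or $D$ is a multiple of $\alpha$. The latter contradicts Lemma \ref{l.basic} (ii), because $D\cdot\Gamma>0>D\cdot C$. This proves the first claim.

By Lemma \ref{l.meet}, $\partial$ embeds $H^4(X)$ into $H^2(\sK)$, which has dimension two. The classes $\partial(\xi^2)=2\xi-\alpha$ and $\partial(\gamma^2)=-2\gamma-\alpha$ have the same nonzero degree on $\Gamma$ but are distinct. Hence they are independent.
\end{proof}

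As $\alpha\cdot\ell=2$, there are rational numbers $a,b$ with
\begin{equation}\label{e.alpha}
2\alpha=(4-a-b)\xi-a\beta-b\gamma .
\end{equation}
By \eqref{e.numbers} and Lemma \ref{l.basic} (ii), whenever $\Sigma_k$ occurs as a fiber of $e$,
\begin{equation}\label{e.ample}
a\ \mbox{ and }\ b-\tfrac12ak\ \mbox{ are positive integers.}
\end{equation}

\begin{lemma}\label{l.q}
There is $j\in\Q$ such that the polynomial
$$q=a\beta^2+b\gamma^2+(4-a-b)\xi^2+j(\xi+\gamma)^2$$
vanishes in $R$. As a polynomial in $\xi,\beta,\gamma$, it is invariant under $s$.
\end{lemma}

\begin{proof}
We have $s(\xi)=\xi-\alpha$, $s(\beta)=\beta+\alpha$ and $s(\gamma)=\gamma+\alpha$. So for any $j$, as polynomials,
$$q-s(q)=\alpha\,\bigl(2(4-a-b)\xi-2a\beta-2b\gamma-4\alpha\bigr),$$
which is zero by \eqref{e.alpha}. Choose $j$ to cancel the $\xi\gamma$-component of $a\beta^2\in H^4(\sU')$. Then the class of $q$ lies in $R_X\cap R_\sK$, and it vanishes by Lemma \ref{l.meet}.
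\end{proof}

We now have a model: take
$$P=\C[\xi,\beta,\gamma]/(q),\qquad P_X=\C[\xi,\gamma^2],\qquad P_\sK=P^s,$$
with bases $\{1,\beta,\gamma,\beta\gamma\}$ and $\{1,\alpha\}$.

\begin{lemma}\label{l.four}
$a+b<4$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{p.finite} (ii). Taking $P'=P_X$ and $P'=\C[\xi,\gamma]$, we see that $\xi,\beta,\gamma$ are pairwise orthogonal. Taking $P'=P_\sK$, we see that $\alpha$ is orthogonal to $2D-(D\cdot\ell)\alpha$ for all $D\in H^2(\sU)$. With $D=\xi,\beta,\gamma$ and \eqref{e.alpha}, this gives
$$|\alpha|^2=(4-a-b)|\xi|^2=a|\beta|^2=b|\gamma|^2 .$$
So we are done if $|\alpha|\ne0$.

Suppose that $|\alpha|=0$. Then $\beta$ and $\gamma$ vanish on $S$, and so $\xi$ does not. It follows that $a+b=4$, and then $q=0$ on $S$ gives $j=0$. Thus $\beta^2\in R_X$, and $R$ has an $R_X$-algebra automorphism $\iota$ changing the signs of both $\beta$ and $\gamma$. By \eqref{e.alpha}, $\iota(\alpha)=-\alpha$. The automorphism $s\iota s\iota$ therefore fixes $\alpha$ and sends $\xi$ to $\xi-2\alpha$.

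Let $n=\dim X$. From $\xi^{n+1}=0$ we get $(\xi-2i\alpha)^{n+1}=0$ for all integers $i$, whence $\xi^n\alpha=0$. This says that $\alpha$ restricts to zero on $\sK_x$, contrary to Lemma \ref{l.basic} (ii).
\end{proof}

Let $m$ be the largest integer such that $\Sigma_m$ occurs as a fiber of $e$. The next two lemmas contradict each other unless $m=0$.

\begin{lemma}\label{l.neg}
Suppose that $m>0$. Then $a=1$, $m\in\{2,3\}$ and $j\le0$. A general fiber of $e$ is $\Sigma_{m-2}$. If $m=2$, then $\Sigma_2$ occurs along a divisor of $X$.
\end{lemma}

\begin{proof}
By \eqref{e.ample} and Lemma \ref{l.four}, $a+1+\frac12am<4$. So $a=1$ and $m\le3$.

{\em Step 1: $I$ contains a nonzero element of degree at most four.}
Let $J$ be an irreducible component of the closed set of $x\in X$ with $\sK_x\cong\Sigma_m$. The Kuranishi space of $\Sigma_m$ has dimension $m-1$, so ${\rm codim}\,J\le m-1$. Pull $\sU$ and $\sU'$ back to a resolution $\widetilde J$ of $J$. The negative sections of the fibers form a section $E$ of $\varphi$. Write $\beta=2E+\nu$, where $\nu$ is a class on the pull-back of $\sU'$. Since $\beta|_E=E|_E$, we have $E(E+\nu)=0$, and so $\beta^2=\nu^2$. By \eqref{e.numbers}, $\nu=\frac m2\gamma+\eta$ with $\eta\in H^2(\widetilde J)$.

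Substitute $\beta^2=\nu^2$ into $q=0$ and use the basis $1,\gamma$ over $H^*(\widetilde J)$. The coefficient of $\gamma$ gives $m\eta=-2j\xi$. The coefficient of $1$ then shows that
$$Q=\Bigl(\frac{m^2}4+b+j\Bigr)\gamma^2+\Bigl(\frac{4j^2}{m^2}+3-b+j\Bigr)\xi^2$$
vanishes on $\widetilde J$. The two coefficients of $Q$ add up to $(\frac m2+\frac{2j}m)^2+3>0$. So $Q\ne0$ in $H^4(X)$ by Lemma \ref{l.degree}, and $J\ne X$.

Thus $m\in\{2,3\}$, and $J$ has codimension one or two. The parity of $k$ is constant in a family of surfaces $\Sigma_k$, so the last two assertions of the lemma follow. By Lemma \ref{l.degree}, the class $[J]$ is a nonzero polynomial in $\xi$ and $\gamma^2$. By the projection formula, the nonzero polynomial $[J]\,Q$ lies in $I$.

{\em Step 2: the invariants of small degree.}
By Proposition \ref{p.finite} (i), there is a nonzero homogeneous $r\in P_X\cap P_\sK$ of degree $d$, with $1\le d\le4$. Put $w=\frac12(\xi+\gamma)$. The subring $\C[\xi,w]\subset P$ is a polynomial ring, and $P_X=\C[\xi,y]$ with $y=w(\xi-w)$.

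The element $r$ is fixed by $s$ and by the automorphism $\beta\mapsto-\beta$ of $P$. These two automorphisms generate the permutation group of the basis
$$\xi,\qquad bw-\tfrac12\xi+\tfrac12\beta,\qquad bw-\tfrac12\xi-\tfrac12\beta$$
of $P^1$. Indeed, by \eqref{e.alpha} the second element is $s(\xi)$, and the third has degree zero on $\ell$. The relation $q=0$ reads $\beta^2=-4(b+j)w^2+4bw\xi-3\xi^2$. Using it, we find that the elementary symmetric functions of this basis are
$$2bw,\qquad\rho w^2,\qquad t=\xi^3-2bw\xi^2+\rho w^2\xi,\qquad\mbox{where }\ \rho=b^2+b+j .$$
So $r$ is a polynomial in $w$ and $t$. No positive power of $w$ lies in $\C[\xi,y]$. Hence, after rescaling, $r=w^{d-3}(t+\kappa w^3)$ with $d\in\{3,4\}$ and $\kappa\in\C$.

If $d=3$, then $r\in\C[\xi,y]$ gives
$$r=\xi^3+\theta\xi y=\xi^3+\theta w\xi^2-\theta w^2\xi$$
for some $\theta$. So $\rho=2b$ and $j=b(1-b)$.

If $d=4$, then $r$ is divisible by $w$, so $r=y(\xi^2+\theta y)$ for some $\theta$. Therefore
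$$t+\kappa w^3=\xi^3+(\theta-1)w\xi^2-2\theta w^2\xi+\theta w^3 .$$
So $\rho=4b-2$ and $j=-(b-1)(b-2)$.

By \eqref{e.ample}, $b\ge1+\frac m2\ge2$. Thus $j\le0$ in both cases.
\end{proof}

\begin{lemma}\label{l.pos}
If $m>0$, then $j>0$.
\end{lemma}

\begin{proof}
Let $\ell$ be general, and let $Y'=\ell\times_X\sU'$, a ruled surface over $\ell$. On $Y'$ we have $\xi^2=\gamma^2=0$ and $\xi\gamma=2$. As $a=1$, the relation $q=0$ gives $\beta^2=-4j$ on $Y'$.

Write $Y_\ell$ as the bundle of lines in a vector bundle $\sV$ of rank two on $Y'$. Choose a saturated invertible subsheaf $L\subset\sV$ having maximal degree on the generic fiber of $Y'\to\ell$. We get an exact sequence
$$0\to L\to\sV\to L'\otimes{\mathcal I}_Z\to0$$
with $L'$ invertible and $Z$ finite. Put $\nu=c_1(L)-c_1(L')$. By Lemma \ref{l.neg}, $\nu=\frac{m-2}2\gamma+\eta\xi$ for some $\eta\in\Q$. Since $\beta^2=c_1(\sV)^2-4c_2(\sV)$,
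\begin{equation}\label{e.j}
-4j=\nu^2-4\,{\rm length}(Z)=2(m-2)\eta-4\,{\rm length}(Z).
\end{equation}

Suppose that $m=2$. If $Z$ were empty, then on each fiber of $Y'\to\ell$ the bundle $\sV$ would be an extension of line bundles of equal degree. All fibers of $Y_\ell\to\ell$ would then be $\Sigma_0$. But $e(\ell)$ meets the ample divisor along which $\Sigma_2$ occurs. So $Z\ne\emptyset$, and $j>0$ by \eqref{e.j}.

Suppose that $m=3$. The subsheaf $L$ defines an effective divisor $E\subset Y_\ell$ with $\beta=2E+\nu$, which cuts out the negative section on a general fiber $\Sigma_1$. As $\ell$ is general, $E$ does not contain the tautological section $\sigma$. By Lemma \ref{l.degree},
$$-1=\beta\cdot\sigma=2E\cdot\sigma-\tfrac12+\eta .$$
So $\eta\le-\frac12$, and $j\ge\frac14$ by \eqref{e.j}.
\end{proof}

Lemmas \ref{l.neg} and \ref{l.pos} show that $m=0$, which proves Proposition \ref{p.ruled}. For the other surfaces we need one more observation.

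\begin{lemma}\label{l.sub}
Let $p=2$, and let $E\subset\sU$ be a divisor such that $E\to X$ is a smooth $\BP^1$-fibration. If $E\cdot\ell=0$, then $X$ is rational homogeneous.
\end{lemma}

\begin{proof}
Every fiber of $\pi$ that meets $E$ is contained in $E$. So $E\to\pi(E)$ is a second smooth $\BP^1$-fibration. As $b_2(E)=2$, the manifold $E$ is Fano and these are its two elementary contractions. By Theorem \ref{t.known} (b), $E=G/B$, and so $X$ is homogeneous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.2}]
We use two facts on isotriviality. First, a smooth projective family of curves of positive genus over a Fano manifold is a product, as is well known. Second, by the theorem of Oguiso and Viehweg \cite{OV}, a smooth projective family of minimal surfaces of nonnegative Kodaira dimension over $\C^\times$ is isotrivial. Hence such a family over $\BP^1$ has isomorphic fibers.

If $p=0$, then $\sU=X$, and so $X=\BP^1$. If $p=1$, then $\sK_x\cong\BP^1$ by the first fact and Proposition \ref{p.Euler} (ii), and Theorem \ref{t.Euler} applies.

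Let $p=2$. By the second fact and Proposition \ref{p.Euler} (ii), $K_\sU$ is not nef over $X$. Let $\varphi:\sU\to\sU'$ be the contraction of a $K_\sU$-negative extremal ray over $X$.

The map $H_2(\sK_x)\to H_2(\sU)$ is injective. So on any fiber where $\varphi$ contracts a curve, it contracts exactly one extremal ray. This ray is generated by a curve $\Gamma$ which is a line in $\BP^2$, a fiber of a ruling, or a $(-1)$-curve. Such a curve deforms to the nearby fibers of $e$, and by properness its class is effective on all of them. Thus $\varphi$ restricts to an extremal contraction of the same type on every $\sK_x$. In the last two cases, \cite{An} shows that $\sU'$ is smooth over $X$ and that $\varphi$ is, respectively, a smooth $\BP^1$-fibration or the blow-up of a section of $\sU'\to X$.

{\em Case 1: $\Gamma$ is a line in $\BP^2$.} Then Theorem \ref{t.Euler} applies.

{\em Case 2: $\varphi$ is a $\BP^1$-fibration.} If the fibers of $\sU'\to X$ are rational, apply Proposition \ref{p.ruled} and Theorem \ref{t.Euler}. Otherwise $\sU'=X\times B$ for a curve $B$ of positive genus. Each $\ell$ maps to a point of $B$, so Lemma \ref{l.sub} applies to a fiber of $\sU\to B$.

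{\em Case 3: $\varphi$ is a blow-up.} Let $E$ be the exceptional divisor. By Lemma \ref{l.sub}, we may assume that $E\cdot\ell\ne0$. Take any class in $H^2(\sK_x)$ orthogonal to $\Gamma$, and lift it to $N\in H^2(\sU)$. Then $N|_E$ is pulled back from $X$, so we may choose the lift with $N|_E=0$. Thus $NE=0$, and \eqref{e.partial} gives
$$(E\cdot\ell)\,N=(N\cdot\ell)\bigl((E\cdot\ell)\alpha-E\bigr).$$
It follows that $\Gamma^\perp\subset H^2(\sK_x)$ has dimension one. The fibers of $\sU'\to X$ therefore have $b_2=1$. They are projective planes or fake projective planes.

In the first case every $\sK_x$ is $\Sigma_1$. The rulings make $e$ a composite of two smooth $\BP^1$-fibrations, contrary to Proposition \ref{p.ruled}.

In the second case $\ell\times_X\sU'$ is a product, by the second fact and the finiteness of the automorphism group of the fiber. A fake projective plane is a ball quotient and contains no rational curve, so the center of the blow-up is a constant section of this product. Then the fibers of $Y_\ell\to\ell$ are isomorphic and not uniruled, contrary to Proposition \ref{p.Euler} (ii).
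\end{proof}

Corollary \ref{c.main} follows from Theorem \ref{t.2} and the list of indices of the rational homogeneous spaces of Picard number one.

\section{The reflection and families of threefolds}\label{s.3}

The following result completes the proof of Theorem \ref{t.main}.

\begin{theorem}\label{t.3}
If $p=3$ and $b_2(\sK_x)=1$, then $X$ is rational homogeneous.
\end{theorem}

Throughout this section we keep these hypotheses. They imply that $b_1(\sK_x)=0$ and $b_2(\sK)=1$. Put $M=2\xi-\alpha\in H^2(\sK)$. By Lemma \ref{l.basic} (ii), $M$ is ample on $\sK$, and its restriction to $\sK_x$ is the integral ample class $-\alpha$.

\begin{lemma}\label{l.b3}
$b_3(\sK_x)=0$.
\end{lemma}

\begin{proof}
Put $V=H^3(\sU)$. As $b_1(\sK)=0$, we have $V=H^3(\sK)$. So $H^3(X)=0$ by Lemma \ref{l.meet}, and $V\cong H^3(\sK_x)$. A basis of $R$ over $R_X$ consists of $1,M,M^2,M^3$ and a basis of $V$.

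In particular $H^5(\sU)=H^5(X)\oplus\xi V$, and for $v\in V$ we can write
$$Mv=u(v)+\xi\,A(v),\qquad u(v)\in H^5(X),\quad A(v)\in V .$$
Applying $\partial$ gives $A(v)=-\partial u(v)$. If $u(v)=0$, then $Mv=0$, so $v=0$ by the hard Lefschetz theorem on $\sK$. Thus $u$ is injective.

For $v,v'\in V$, we have $u(v)v'=Mvv'-\xi A(v)v'$. Since $H^3(X)=0$, the space $H^6(\sU)$ lies in the $R_X$-span of $1,M,M^2,M^3$. So, modulo this span, the right side is a multiple of $M^4$. On the other hand, $v\otimes v'\mapsto u(v)v'$ is injective on $V\otimes V$ modulo the same span. Hence $\dim V\le1$. As $\dim V$ is even, $V=0$.
\end{proof}

Now $1,M,M^2,M^3$ is a basis of $R$ over $R_X$. By Lemma \ref{l.meet}, $H^4(X)=\Q\xi^2$. So there is a relation
\begin{equation}\label{e.quartic}
M^4-4\mu\,\xi M^3+\rho\,\xi^2M^2-u_3M+u_4=0
\end{equation}
with $\mu,\rho\in\Q$ and $u_i\in H^{2i}(X)$.

\begin{lemma}\label{l.mu}
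$0\le\mu\le2$.
\end{lemma}

\begin{proof}
The space $H^4(\sU)$ has basis $\xi^2,\xi M,M^2$. So $\partial u_3$ is a linear combination of $M^2$ and $\alpha^2$. Let $P=\C[\xi,M,u_3]$ be the polynomial ring on three variables of degrees $1,1,3$, and define $u_4\in P$ by \eqref{e.quartic}. The subrings
$$P_X=\C[\xi,u_3,u_4],\qquad P_\sK=\C[M,\ \alpha^2,\ u_3-\tfrac12\alpha\,\partial u_3],$$
with bases $\{1,M,M^2,M^3\}$ and $\{1,\alpha\}$, form a model.

By Proposition \ref{p.finite} (ii), $M-\mu\xi$ is orthogonal to $\xi$, and $\alpha$ is orthogonal to $M$. Since $\alpha=2\xi-M$, we obtain
$$|M|^2=2\mu|\xi|^2,\qquad|\alpha|^2=2(2-\mu)|\xi|^2 .$$
It remains to check that $|\xi|\ne0$. Otherwise $\xi$ and $M$ vanish on $S$. As $S$ is a union of fibers over $\Spec P_X$, all four roots of \eqref{e.quartic} then vanish at each point of $S$. So $u_3$ vanishes on $S$ too. This is impossible, because $S$ is nonempty and misses the vertex.
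\end{proof}

\begin{proof}[Proof of Theorem \ref{t.3}]
Write $c_i=c_i(T^e)$. By Lemma \ref{l.basic} (i), $c_1=rM-3\xi$ for some $r\in\Q$, and so $-K_{\sK_x}\equiv rM$.

Let $\Omega^i_e$ be the sheaves of relative forms. By Lemma \ref{l.b3}, their higher direct images under $e$ are trivial bundles or zero. In terms of Chern roots $z_1,z_2,z_3$ of $T^e$, we have the familiar identity
$$\sum_i(-1)^i\,i\,{\rm ch}(\Omega^i_e)\,{\rm td}(T^e)=-\sum_i\frac{z_i}{\exp(z_i)-1}\prod_{k\ne i}z_k=-c_2+\tfrac32c_3-\tfrac1{12}c_1c_3+\cdots .$$
So the Grothendieck--Riemann--Roch theorem gives $e_*(c_1c_3)=0$.

The class of the diagonal of $\sU\times_X\sU$ is $\sum_iM^i\otimes M_i'$, where $\{M_i'\}$ is the $R_X$-basis dual to $\{M^i\}$ under $e_*$. Restricting to the diagonal gives $c_3=\sum_iM^iM_i'$. Hence $e_*(uc_3)={\rm tr}_{R/R_X}(u)$ for $u\in H^2(\sU)$. By \eqref{e.quartic},
$$0=e_*(c_1c_3)=4(r\mu-3)\,\xi .$$
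Lemma \ref{l.mu} now gives $r\ge\frac32$.

Thus $\sK_x$ is a Fano threefold of index at least two with $b_2=1$ and $b_3=0$. By the classification \cite{IP}, it is $\BP^3$, the quadric $Q^3$, or the quintic del Pezzo threefold. These three have different anticanonical degrees, so $\sK$ is isotrivial. Each has a reductive automorphism group. By Theorem \ref{t.Euler}, the inhomogeneous quintic threefold does not occur, and $X$ is rational homogeneous.
\end{proof}

\end{document}
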